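\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bG}{\mathbb{G}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
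\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Notation}[theorem]{Notation}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{EG}[theorem]{Example}

\begin{document}

\title{Stable maps with a twist in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the twisted stable maps of Abramovich and Vistoli from curves to sources of any dimension, and from Deligne--Mumford targets to quotient stacks with a projective good moduli space. The sources are semi-log canonical stacks whose log canonical class is ample over the target. Their moduli stack is a disjoint union of proper Deligne--Mumford stacks with projective coarse spaces, even when the target is not separated. The proof descends the theory of stable pairs along a smooth atlas of the target which is itself proper. As an application, we compactify the moduli of birational classes of maximal variation fibrations with K-stable Fano or canonically polarized general fiber, over bases of any dimension.
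\end{abstract}

\maketitle

\section{Introduction}

Kontsevich's stable maps compactify the space of curves in a projective variety. When the target is a moduli stack, a map is a family of the objects it classifies, and nodal curves no longer provide enough limits. Abramovich and Vistoli \cite{AV} found the missing ones by allowing orbifold structure at the nodes. In another direction, the theory of stable pairs \cite{Kol23} makes it possible to raise the dimension of the source. Stable maps to a projective \emph{scheme} were constructed by Alexeev \cite{Ale} for surfaces and by Dervan and Ross \cite{DR} in general.

One would like both generalizations at once. Patakfalvi asks for this in \cite[\S 1]{Pat}, where it is the tool needed to follow a fibration to the boundary of the moduli of stable varieties. There are two obstacles. Twisted curves have explicit local models, while in higher dimension stabilizers appear along semi-log canonical (slc) singularities, which are not classified. Moreover, many natural targets, such as GIT quotient stacks and the K-moduli stacks of Fano varieties, are not separated.

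This paper deals with both. The objects are modeled on the twisted stable pairs of Bejleri and Inchiostro \cite{BI}, which correspond to the target $\Spec k$. Fix an integer $I\ge 1$. Over a point, a \emph{twisted stable map} to $\cM$ amounts to a proper representable morphism
$$f\colon (X,\Delta)\to \cM$$
from an slc pair, with $I\Delta$ integral and $K_X+\Delta$ ample over $\cM$. To define families one replaces $X$ by the stack on which $I(K_X+\Delta)$ becomes Cartier, as in \cite{AH,BI}. A family is then a flat family whose fibers are twisted stable maps (Definition \ref{def:tsm}).

\subsection{Deligne--Mumford targets}
We call a stack \emph{projective} if it is a global quotient with a projective good moduli space (Definition \ref{def:proj}). The first result answers Patakfalvi's question.

\begin{theorem}[Theorem \ref{thm:DM}]\label{intro1}
Let $\cM$ be a projective Deligne--Mumford stack, and let $H$ be very ample on its coarse space. Twisted stable maps to $\cM$ from $n$-dimensional orbifolds, with fixed
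$$w=(K_X+\Delta+(2n+1)f^*H)^n,$$
form a proper Deligne--Mumford stack with a projective coarse moduli space.
\end{theorem}

For $n=I=1$ these stacks contain the balanced twisted stable maps of \cite{AV}, with unordered markings. For $\cM=\Spec k$ and $I=1$ they are the stacks $\cK_{n,w}$ of \cite{BI}. The targets $BG$ and $\overline{\cM}_g$ give compact moduli of Galois covers and of families of curves over bases of any dimension. A preprint of Jiang and Tseng \cite{JT} considers maps to projective Deligne--Mumford stacks from certain stacky log surfaces.

\subsection{Artin targets}
The main result is that the target need not be Deligne--Mumford.

\begin{theorem}[Theorems \ref{thm:proper} and \ref{thm:projective}]\label{intro2}
Let $\cM$ be any projective stack and let $n\in\bZ$. The stack $\cK_n(\cM)$ of twisted stable maps to $\cM$ with $n$-dimensional source is a disjoint union of proper Deligne--Mumford stacks with projective coarse moduli spaces.
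\end{theorem}

The pieces are the level sets of a single numerical invariant, the volume of Section \ref{sec:volume}. We do not assume that $\cM$ is smooth, reduced or irreducible, or that it has a stable point.

Since $f$ is proper, the source may now be an Artin stack, and this is what restores uniqueness of limits (Example \ref{ex:artin}). A map from a projective variety is proper if it lands in the stable locus of $\cM$. A map which does so only generically enters the theory through its canonical model, described below. For curves, compactifications with Artin targets are provided by quasimaps \cite{CKM} and their extension by Di Lorenzo and Inchiostro \cite{DLI}. Those keep the source a twisted curve and allow base points, so they differ from ours even for $n=1$. Unlike them, we do not obtain a virtual class.

\subsection{Applications to fibrations}
Let $\cM^s\subset\cM$ be the stable locus.

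\begin{theorem}[Theorem \ref{thm:bir}]\label{intro3}
Consider maps $Y\to\cM^s$ from $n$-dimensional varieties whose general fibers are finite, or more generally of general type. Their birational equivalence classes are the points of an open substack of $\cK_n(\cM)$.
\end{theorem}

For the K-moduli stack this gives a separated moduli space for birational classes of Fano fibrations of maximal variation with K-stable general fiber. No condition is placed on the special fibers or on the base. The space has a projective compactification whose points are families of K-semistable Fano varieties over slc stacks (Corollary \ref{cor:fano}).

\subsection{Proper atlases}
We never analyze the stabilizers of a limit. Instead we construct a smooth surjection $\cN\to\cM$ from a \emph{proper} Deligne--Mumford stack, which in each fiber is a scheme away from codimension two (Proposition \ref{prop:atlas}). A twisted stable map pulls back to a stable map to the coarse space of $\cN$, where the minimal model program applies. Limits, bounds and positivity can then be brought back to $\cM$ by descent. The dimension goes up in the process, so the argument uses stable pairs of high dimension even for curves.

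The atlas combines two known ideas. One is Totaro's approximation of quotient stacks \cite{Tot}. The other is to remove strictly semistable points by multiplying with a flag variety, as in Dolgachev and Hu \cite{DH}. Related constructions appear in \cite{Hen,DLI}.

\subsection{Outline}
Section \ref{sec:back} collects what we use about stable pairs. Section \ref{sec:atlas} constructs the atlas. Section \ref{sec:moduli} defines $\cK_n(\cM)$ and shows that it is algebraic. Theorems \ref{intro1} and \ref{intro2} are proved in Section \ref{sec:proper}, and Theorem \ref{intro3} in Section \ref{sec:bir}. Section \ref{sec:ex} gives two examples.

\subsection*{Conventions}
The ground field $k$ is algebraically closed of characteristic $0$, and base schemes are locally of finite type over $k$. Pairs are nonempty and pure dimensional, but may be disconnected. Singularities of stacks are defined on smooth charts. We abbreviate Deligne--Mumford to DM. The letter $C$ denotes a smooth curve with a point $0$, and $C^*=C\smallsetminus\{0\}$. A \emph{base change} of $C$ is a nonconstant map to it from another such pointed curve, which we shrink freely.

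\section{Background on projective stacks and stable pairs}\label{sec:back}

This section fixes the class of targets, states the results on stable pairs that we take as input, and treats maps to a scheme.

\subsection{Projective stacks}

\begin{Def}\label{def:proj}
A \emph{projective stack} is a quotient $\cM=[W/G]$, where $G$ is reductive and $W$ is a scheme of finite type with an invariant affine morphism to a projective scheme $M$, such that $\cO_M$ is the sheaf of invariants of $\cO_W$.
\end{Def}

Thus $q\colon\cM\to M$ is a good moduli space. Examples are the stacks $[Y^{ss}/G]$ of projective GIT, the projective DM stacks of \cite{Kre}, the moduli stacks of stable pairs, and the K-moduli stacks \cite{Xu}. The morphism $q$ is universally closed, and $q_*$ is exact, preserves coherence and commutes with base change \cite{Alp}. Every coherent sheaf on $\cM$ is a quotient of a vector bundle.

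Embedding $G$ in $\SL_r$ and replacing $W$ by $(W\times\SL_r)/G$, we assume that $G=\SL_r$ with $r\geq 2$. For a stack $\cX$ over $\cM$ we have $\dim\cX=\dim(\cX\times_\cM W)-\dim G$. The canonical sheaf of $\cX$ descends from that of $\cX\times_\cM W$.

\subsection{Stable pairs}
A pair $(Z,\Delta)$ is \emph{stable} if it is projective and slc, with $K_Z+\Delta$ ample. A flat family $(Z,\Delta)\to C$ is \emph{locally stable} if $(Z,\Delta+Z_c)$ is slc for all $c\in C$. Equivalently, $K_Z+\Delta$ is $\bQ$-Cartier and the fibers are slc pairs \cite[2.3]{Kol23}. This property is preserved by base change. The family is \emph{stable} if in addition it is projective with $K_Z+\Delta$ ample over $C$.

If $\pi\colon Z\to B$ is flat and projective and $L$ is relatively ample, we write $\lambda(L)$ for the leading coefficient in the Knudsen--Mumford expansion of $\det\pi_*L^j$ \cite{KM}. It commutes with base change.

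\begin{theorem}\label{thm:input}
The following hold.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.1]{HMX}, \cite[Chapter 8]{Kol23})} Fix $d$, $I$ and $v$. There are $m$, $t$, $e$ such that every stable pair of dimension $d$ and volume $v$ with $I\Delta$ integral satisfies the following: $m(K_Z+\Delta)$ is Cartier and very ample, it has at most $t$ independent sections, and $\Delta\cdot(K_Z+\Delta)^{d-1}\le e$.
\item \textup{(\cite[Theorem 2.51]{Kol23})} A stable family over $C^*$ extends to a stable family over $C$ after a base change.
\item \textup{(\cite[Theorem 1.1]{HX})} Let $Y\to U$ be a projective morphism of normal varieties and let $(Y,\Delta)$ be dlt. Suppose that the pair has a good minimal model over an open subset of $U$ whose preimage meets every stratum of $\lfloor\Delta\rfloor$. Then it has one over $U$.
\item \textup{(\cite{KP,PX})} Let $(Z,\Delta)\to B$ be a family of stable pairs over a normal proper variety, with $m(K_{Z/B}+\Delta)$ Cartier. If each fiber is isomorphic to only finitely many others, then $\lambda(m(K_{Z/B}+\Delta))$ is ample.
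\end{enumerate}
\end{theorem}

\subsection{Stable maps to a scheme}
For projective targets the next three lemmas belong to the theory of \cite{Ale,DR}. We give proofs, since we need uniqueness over a target which is not proper.

\begin{Lemma}\label{lem:ample}
Let $(Z,\Delta)$ be a projective slc pair of dimension $d$. Let $g\colon Z\to N$ be a morphism to a projective scheme with $K_Z+\Delta$ relatively ample, and let $A$ be very ample on $N$. Put $c=2d+1$ and $D=K_Z+\Delta+cg^*A$. Then $D$ is ample and $D-g^*A$ is nef. For general $A_1,\dots,A_c\in|A|$, the pair $(Z,\Delta+\sum g^*A_i)$ is stable.
\end{Lemma}

\begin{proof}
We may pass to the normalization. Every $(K_Z+\Delta)$-negative extremal ray is spanned by a curve of degree at least $-2d$ \cite[Theorem 1.1]{Fuj}, and $g$ does not contract this curve. Hence $K_Z+\Delta+2d\,g^*A$ is nef. The class $K_Z+\Delta+a\,g^*A$ is ample for $a\gg0$, and so by convexity for all $a>2d$. The last statement is Bertini's theorem.
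\end{proof}

\begin{Lemma}\label{lem:unique}
Let $S$ be a scheme of finite type. For $i=1,2$, let $Z_i\to S\times C$ be proper, with $(Z_i,\Delta_i)\to C$ locally stable and $K_{Z_i}+\Delta_i$ ample over $S\times C$. Then any isomorphism of the two pairs over $S\times C^*$ extends uniquely over $S\times C$.
\end{Lemma}

\begin{proof}
We may take $S$ and $C$ affine. Let $(Z^*,\Delta^*)$ be the common open part, and let $s$ be a section of $m(K_{Z^*}+\Delta^*)$ with $m$ divisible. View $s$ as a rational $m$-canonical form on each irreducible component.

We claim that $s$ extends to a section of $m(K_{Z_i}+\Delta_i+Z_{i,0})$ if and only if it has a pole of order at most $m$ along every divisorial valuation with a center on $Z_{i,0}$. The condition is necessary since $(Z_i,\Delta_i+Z_{i,0})$ is slc. It is sufficient since it applies to the components of $Z_{i,0}$, and $Z_i$ is $S_2$.

By properness, the valuations in question are those with a center on $S\times\{0\}$, and these do not depend on $i$. So the two section rings agree. Taking $\Proj$ gives the extension.
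\end{proof}

\begin{Lemma}\label{lem:exist}
Let $N$ be a projective scheme. Let $Z^*\to N\times C^*$ be proper, with $(Z^*,\Delta^*)\to C^*$ locally stable and $K_{Z^*}+\Delta^*$ ample over $N\times C^*$. After a base change, these data extend over $C$ with the same properties.
\end{Lemma}

\begin{proof}
Embed $N$ in $\bP^s$. Consider the normalization of $Z^*$, with the conductor added to the boundary. By semistable reduction, after a base change it has a log resolution which extends to a smooth $Y$, projective over $\bP^s\times C$, such that $Y_0$ is reduced and $\Delta_Y+Y_0$ has simple normal crossings. Here $\Delta_Y$ is the strict transform of the boundary plus the reduced horizontal exceptional divisor. All strata of $\Delta_Y$ dominate $C$.

By Theorem \ref{thm:input}(3), the pair $(Y,\Delta_Y)$ has a log canonical model $(Z',\Delta')$ over $\bP^s\times C$. It extends the normalization of $Z^*$. It is locally stable over $C$, because $Y_0$ is pulled back from the base.

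Let $\Theta$ be the pullback of a sum of $2d+1$ general hyperplanes, where $d$ is the dimension of the fibers. By Bertini's theorem and Lemma \ref{lem:ample}, after shrinking $C$ both $(Z',\Delta'+\Theta)\to C$ and $(Z^*,\Delta^*+\Theta)\to C^*$ are stable. By Theorem \ref{thm:input}(2), we may assume that the second family extends to a stable family $Z\to C$. Its normalization is $Z'$, by Lemma \ref{lem:unique} with $S=\Spec k$.

The graph of $Z\dashrightarrow N$ is the image of $Z'$, so it is finite over $Z$. It maps isomorphically to $Z$ over $Z^*$ and over the generic points of $Z_0$, where $Z$ is smooth. As $Z$ is $S_2$, the graph is isomorphic to $Z$, and $Z\to N$ is a morphism. Thus $\Theta$ is a Cartier divisor pulled back from $N$, and removing it from the boundary gives the required family.
\end{proof}

\section{A proper atlas for a projective stack}\label{sec:atlas}

From now on $\cM=[W/G]$ is a projective stack with $G=\SL_r$.

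\subsection{Construction of the atlas}

\begin{Prop}\label{prop:atlas}
There are a smooth projective $G$-variety $F$ and open substacks
$$N^\circ\subset\cN\subset\overline\cN:=[(W\times F)/G]\xrightarrow{\ p\ }\cM$$
with the following properties.
\begin{enumerate}
\item $\cN$ is a proper DM stack with a projective coarse space $N$.
\item Some very ample line bundle $A$ on $N$ pulls back to the restriction of a line bundle $\cA$ on $\overline\cN$, which is the product of a $G$-linearized line bundle on $F$ and a line bundle on $M$.
\item $N^\circ$ is a scheme, and its complement has codimension at least $2$ in every fiber of $p$.
\item If $\cM$ is DM, then $\cN=\overline\cN$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $V=\Hom(k^{r+1},k^r)\oplus k^2$, where $G$ acts on $k^r$ and trivially on the other spaces. Let $U\subset\bP(V)$ be the set of lines spanned by vectors $(\alpha,u)$ with $\alpha$ of rank $r$ and $u\neq0$. Its complement has codimension $2$. The orbit of such a vector is closed, being cut out by the values of $u$ and of the maximal minors of $\alpha$. The stabilizer of the line it spans is trivial. So $U$ consists of GIT stable points with trivial stabilizer.

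Fix a maximal torus $T$ inside a Borel subgroup $Q$, and put $F=\bP(V)\times G/Q$. Only finitely many subgroups of $T$ occur as stabilizers of points of $W\times\bP(V)$. Let $T_1,\dots,T_l$ be their nontrivial identity components. Choose an ample line bundle $L$ on $G/Q$ whose character $\chi$ at the base point is nontrivial on every $T_i$. This is possible because a Weyl chamber is not covered by finitely many proper subspaces.

Put $L_a=\cO(a)\boxtimes L$. For $a\gg0$, the set $U\times G/Q$ is stable in $F$ \cite[Proposition 2.18]{GIT}. Also, for $a\gg 0$, the character $\chi-a\mu$ is nontrivial on every $T_i$, for every weight $\mu$ of $V$. Fix such an $a$.

Consider GIT on $W\times F$ for $L_a$, relative to $M$. We claim that every semistable point is stable. Otherwise there is a semistable point $z$ whose orbit is closed in the semistable locus and whose stabilizer has positive dimension. That stabilizer is reductive and lies in a Borel subgroup, so its identity component is a torus. After translating $z$, we may assume that its last coordinate is the base point of $G/Q$ and that this torus lies in $T$. It is then one of the $T_i$, and it acts on the fiber of $L_a$ at $z$ by a character $\chi-a\mu\neq 0$. So every invariant section of a power of $L_a$ vanishes at $z$, a contradiction.

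Let $\cN=[(W\times F)^{ss}/G]$. By the claim it is a separated DM stack. Its coarse space is the GIT quotient, which is projective over $M$. This proves (1). For (2), take a divisible power of $L_a$ twisted by a sufficiently ample line bundle on $M$.

Invariant sections on $F$ pull back to $W\times F$, so $W\times U\times G/Q$ is semistable. Its stabilizers are trivial, so its quotient $N^\circ$ is an open subscheme of both $\cN$ and $N$. This proves (3).

If $\cM$ is DM, then $G$ acts on the affine cone over $W\times F$ with finite stabilizers. All its orbits are therefore closed, and every point of $W\times F$ is semistable. This proves (4).
\end{proof}

\begin{Notation}
We fix such an atlas. Both $N^\circ\to\cM$ and $\cN\to\cM$ are smooth and surjective. For a stack $\cT$ over $\cM$, its pullbacks to $N^\circ$, $\cN$ and $\overline\cN$ are denoted by $\cT^\circ\subset\cT_\cN\subset\overline\cT$. We write $\omega_p$ for the relative canonical bundle of $p$.
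\end{Notation}

\begin{Lemma}\label{lem:hartogs}
Let $\cT$ be a Noetherian stack over $\cM$, and let $j\colon\cT^\circ\to\overline\cT$ be the inclusion. Then $p^*\cF=j_*j^*p^*\cF$ for every coherent sheaf $\cF$ on $\cT$. Pulling back coherent sheaves from $\cT$ to $\cT^\circ$, or to $\cT_\cN$, is fully faithful.
\end{Lemma}

\begin{proof}
The morphism $p$ is flat with smooth fibers. By Proposition \ref{prop:atlas}(3) and the depth formula for flat morphisms, $p^*\cF$ has depth at least $2$ along the complement of $\cT^\circ$. This gives the first statement, and the same holds with $\cT_\cN$ in place of $\cT^\circ$. The second follows since $p_*p^*\cF=\cF$.
\end{proof}

\subsection{Hilbert schemes}
For a stack $\cY$, let $\Hilb(\cY)$ be the functor of closed substacks of $\cY\times B$ which are flat over $B$. If $\cY$ is proper and DM, this is a separated algebraic space, locally of finite type \cite[Theorem 1.1]{OS}. Algebraicity for Artin stacks is known in great generality \cite{HLP}. We need a more precise statement in order to transfer boundedness.

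\begin{Prop}\label{prop:hilb}
Let $\cY\to\cM$ be a proper morphism with DM fibers. Then pullback identifies $\Hilb(\cY)$ with a closed subspace of $\Hilb(\cY_\cN)$.
\end{Prop}

\begin{proof}
Let $\cZ\subset\cY_\cN\times B$ be flat over $B$. Let $\cZ_1$ and $\cZ_2$ be its two preimages in $(\cY\times_\cM\cN\times_\cM\cN)\times B$. By descent, $\cZ$ comes from $\cY\times B$ exactly when $\cZ_1=\cZ_2$. Exchanging the two factors shows that this is equivalent to $\cZ_1\subset\cZ_2$. We must show that this is a closed condition on $B$.

The stack $\cZ_1$ is open in $\overline\cZ=\cZ\times_\cM\overline\cN$, which is a DM stack, proper and flat over $B$. By Lemma \ref{lem:hartogs}, it is schematically dense there, and remains so after any base change. Extend the ideal of $\cZ_1\cap\cZ_2$ in $\cZ_1$ to a coherent ideal $\mathcal J$ on $\overline\cZ$. Then $\cZ_1\subset\cZ_2$ holds over $B'\to B$ if and only if $\mathcal J\to\cO_{\overline\cZ}$ pulls back to zero. The functor of homomorphisms from $\mathcal J$ to $\cO_{\overline\cZ}$ is an affine $B$-scheme \cite[Theorem D]{Hall}, so this is a closed condition.
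\end{proof}

\section{The moduli space of twisted stable maps}\label{sec:moduli}

We first parametrize polarized stacks over $\cM$, then add the boundary, and finally define the volume.

\subsection{The stack of polarized maps}

\begin{Def}\label{def:pol}
A \emph{polarized map} over $B$ is a proper morphism $f\colon\cX\to\cM\times B$ with DM fibers, together with a line bundle $\cL$ on $\cX$, such that:
\begin{enumerate}
\item $\cX$ is flat over $B$;
\item the morphism $\cX\to\cM\times B\times B\bG_m$ given by $(f,\cL)$ is representable;
\item locally on $B$, a power of $\cL$ descends to a relatively ample line bundle on the relative coarse space $X\to\cM\times B$.
\end{enumerate}
\end{Def}

By (2), polarized maps form a stack in groupoids $\fP$. Note that $\cX\to B$ is universally closed.

\begin{Prop}\label{prop:pol}
The stack $\fP$ is algebraic and locally of finite type, and its diagonal is quasi-affine.
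\end{Prop}

\begin{proof}
Let $\cV=\bigoplus_{j=a}^{2a-1}\cV_j$ be a graded vector bundle on $\cM$, with $a>0$. Let $\cP(\cV)\to\cM$ be the associated bundle of weighted projective stacks. By Proposition \ref{prop:hilb}, $H_\cV=\Hilb(\cP(\cV))$ is a separated algebraic space, locally of finite type. Restricting $\cO(1)$ gives a morphism $H_\cV\to\fP$.

Take an object $(\cX,f,\cL)$ over $B$, and put $\cE=\bigoplus_j f^*\cV_j^\vee\otimes\cL^j$. Then $H_\cV\times_\fP B$ is the functor of those sections of $\cE$ which define a closed embedding into $\cP(\cV)\times B$. This is an open condition on the section, because $\cX$ and $\cP(\cV)\times B$ are universally closed over $B$.

The functors $Rf_*$, $q_*$ and the derived pushforward along $M\times B\to B$ preserve coherence, have finite cohomological dimension and satisfy derived base change. Since $\cE$ is flat over $B$, its cohomology is thus computed by a perfect complex on $B$, compatibly with base change. So the sections of $\cE$ form an affine $B$-scheme of finite type. It is a vector bundle over the open set where the fibers of $\cE$ have no higher cohomology. Hence $H_\cV\to\fP$ is representable and quasi-affine, and it is smooth on the corresponding open subspace $H'_\cV$.

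We show that the spaces $H'_\cV$ cover $\fP$. Take an object over $k$, with relative coarse space $\pi\colon\cX\to X$. Choose $a$ so that $\cL^a$ descends to a relatively very ample line bundle, and so that for $j\ge a$ the sheaf $\pi_*\cL^j$ is relatively globally generated and has no higher direct images on $\cM$. Choose surjections $\cV_j\to f_*\cL^j$ from vector bundles.

Smooth locally on $\cM$, condition (2) says that the $\bG_m$-torsor of $\cL$ is $\Spec_X\bigoplus_{j\in\bZ}\pi_*\cL^j$. Where a local section $s$ of $\cV_a$ does not vanish, its coordinate ring is generated by $s^{-1}$ and the sections of $\cV$. So the proper morphism $\cX\to\cP(\cV)$ is a closed embedding. We may replace each $\cV_j$ by $\cV_j\otimes H^0(M,\cO(e))\otimes q^*\cO(-e)$, where $\cO(1)$ is ample on $M$. For $e\gg0$, Serre vanishing on $M$ kills the higher cohomology of $\cE$. Thus $\fP$ is algebraic.

Finally, let $\xi_1,\xi_2$ be objects over $B$, where $\xi_2$ lifts to $H_\cV$. Since $H_\cV$ is separated, $\operatorname{Isom}(\xi_1,\xi_2)$ is closed in $H_\cV\times_{\fP,\xi_1}B$. It is therefore quasi-affine over $B$.
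\end{proof}

\subsection{The stack $\cK_n(\cM)$}
The boundary is recorded by a homomorphism of sheaves. This idea of Koll\'ar is used in \cite{KP}, and for $I=1$ in \cite{BI}. The integer $I$ is fixed, and we omit it from the notation.

\begin{Def}\label{def:tsm}
A \emph{twisted stable map} of dimension $n$ over $B$ is a polarized map $(\cX,f,\cL)$, together with a homomorphism $\phi\colon\omega_{\cX/B}^{\otimes I}\to\cL$ on the relative Gorenstein locus, such that for every geometric point $b$:
\begin{enumerate}
\item $\cX_b$ is demi-normal of pure dimension $n$, and $f_b$ is representable away from codimension $2$;
\item $\phi_b$ is an isomorphism at the generic points and at the codimension one singular points of $\cX_b$;
\item $(\cX_b,\Delta_b)$ is slc, where $I\Delta_b$ is the divisor of $\phi_b$.
\end{enumerate}
These objects form a stack $\cK_n(\cM)$.
\end{Def}

Thus $\cL_b=\cO(I(K_{\cX_b}+\Delta_b))$. All three conditions concern the fibers, so the infinitesimal deformations of a twisted stable map are just the flat deformations of $(\cX,f,\cL,\phi)$. We do not compare the resulting scheme structure with the one given by K-flatness \cite{Kol23}.

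\begin{Prop}\label{prop:alg}
The stack $\cK_n(\cM)$ is algebraic and locally of finite type, with quasi-affine diagonal.
\end{Prop}

\begin{proof}
Conditions (1)--(3) can be tested on $\cX_\cN\to B$, which is a flat proper family of DM stacks. Demi-normality and pure dimension are open conditions on such a family; see \cite[\S3]{BI}. The locus where $f$ is not representable is closed, so the rest of (1) is open by semicontinuity of fiber dimension.

Assume (1), and extend $\omega_{\cX/B}^{\otimes I}$ from the relative Gorenstein locus to a coherent sheaf $\cF$ on $\cX$. The fibers are $S_2$ and Gorenstein in codimension one. Hence, after any base change, the choices of $\phi$ are the homomorphisms $\cF\to\cL$ \cite[Proposition 3.5]{HK}. By Lemma \ref{lem:hartogs} these may be computed on $\cX_\cN$, so they form an affine $B$-scheme of finite type \cite[Theorem D]{Hall}.

Condition (2) is open, again by semicontinuity of fiber dimension. Condition (3) is constructible, by spreading out a log resolution, and is stable under generization, by inversion of adjunction; see \cite[Lemma 5.10]{KP} or \cite[\S3]{BI}. So $\cK_n(\cM)$ is open in a stack which is affine and of finite type over an open substack of $\fP$.
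\end{proof}

Over a point or a curve the twist carries no extra information.

\begin{Lemma}\label{lem:untwist}
Let $B$ be $\Spec k$ or a smooth curve. Taking the relative coarse space is an equivalence from $\cK_n(\cM)(B)$ to the groupoid of proper representable morphisms $(X,\Delta)\to\cM\times B$ such that $(X,\Delta)$ is slc and, if $B$ is a curve, locally stable over $B$, the fibers over $B$ have dimension $n$, the divisor $I\Delta$ is integral, and $K_X+\Delta$ is ample over $\cM\times B$.
\end{Lemma}

\begin{proof}
By \cite[\S5]{AH}, applied on smooth charts of $\cM$, a twisted stable map is recovered from its relative coarse space as
\begin{equation}\label{eq:AH}
\cX=\Big[\Spec_X\bigoplus_{j\in\bZ}\cO_X\big(jI(K_{X/B}+\Delta)\big)\Big/\bG_m\Big].
\end{equation}
The fibers of $\cX\to X$ over $B$ are locally quotients by groups acting freely in codimension one. So the fibers of $(X,\Delta)$ are slc \cite[2.43]{Kol13}, and $(X,\Delta)$ is locally stable.

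Conversely, given $(X,\Delta)$, define $\cX$ by \eqref{eq:AH}. Its charts are cyclic covers of charts of $X$ which are \'etale in codimension one. Hence $(\cX,\Delta)$ is locally stable as well, and its fibers are slc. At a codimension one point of a fiber of $X$, either $X\to B$ is smooth, or it is nodal and $\Delta=0$. In both cases $I(K_X+\Delta)$ is Cartier, so $\cX\to X$ is an isomorphism there. Thus $\cX$ is a twisted stable map.
\end{proof}

\subsection{The volume}\label{sec:volume}
Put $d=n+\dim F$ and $c=2d+1$. Given a twisted stable map over $B$, let $Z$ be the coarse space of $\cX_\cN$, with its proper morphism $g\colon Z\to N\times B$. The scheme $Z$ is flat over $B$ and its formation commutes with base change. It is also the coarse space of $X_\cN$, and $g^{-1}(N^\circ\times B)=X^\circ$. The $\bQ$-line bundle $\cL^{1/I}\otimes\omega_p\otimes\cA^c$ descends to a $\bQ$-line bundle $D$ on $Z$.

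\begin{Lemma}\label{lem:Z}
Suppose $B=\Spec k$, and let $\Delta_Z$ be the divisor induced by $\Delta$.
\begin{enumerate}
\item The pair $(Z,\Delta_Z)$ is slc of dimension $d$, and $K_Z+\Delta_Z$ is $g$-ample. Moreover $D=K_Z+\Delta_Z+cg^*A$, and $D$ is ample.
\item The map $(Z,\Delta_Z)\to N$ determines the twisted stable map up to isomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
The stack $X_\cN$ is smooth over $X$, so it is slc. It agrees with $Z$ on $X^\circ$, whose complement has codimension at least $2$. Hence $(Z,\Delta_Z)$ is slc. Its log canonical class pulls back to the sum of $K_X+\Delta$ and the class of $\omega_p$. The latter comes from $\cN$, so $K_Z+\Delta_Z$ is $g$-ample. Lemma \ref{lem:ample} completes the proof of (1).

For (2), the pair $(X^\circ,\Delta)$ over $N^\circ$ determines the pullback to $N^\circ$ of the graded algebra $\bigoplus_j f_*\cO_X(jm(K_X+\Delta))$, for $m$ divisible. By Lemma \ref{lem:hartogs} it determines the algebra itself, and thus $X\to\cM$ and $\Delta$.
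\end{proof}

\begin{Def}
The \emph{volume} of a twisted stable map is $v=D^d$. It depends on the chosen atlas, and it is locally constant in families since $Z$ is flat. We write $\cK_{n,v}(\cM)$ for the open and closed substack where the volume is $v$.
\end{Def}

\section{Properness and projectivity}\label{sec:proper}

In this section we transfer the four parts of Theorem \ref{thm:input} from $Z$ to $X$.

\subsection{Boundedness}

\begin{Prop}\label{prop:bounded}
The stack $\cK_{n,v}(\cM)$ is of finite type.
\end{Prop}

\begin{proof}
Let $\Sigma$ be the set of its $k$-points, viewed as pairs $(X,\Delta)\to\cM$. It suffices to cover $\Sigma$ by the image of a scheme of finite type. There are three steps.

\emph{A uniform embedding.} By Lemma \ref{lem:ample} and Theorem \ref{thm:input}(1), there are $m$ and $t$, with $I\mid m$, such that for every member of $\Sigma$ the divisor $mD$ is Cartier and $t$ of its sections embed $Z$. The numbers $\Delta_Z\cdot D^{d-1}$ are bounded as well.

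Put $\cB=(\omega_p\otimes\cA^c)^m$. On $X^\circ$ we have $\cO(mD)=\cO_X(m(K_X+\Delta))\otimes\cB$. Since $X^\circ\to X$ is smooth and surjective, $L:=\cO_X(m(K_X+\Delta))$ is invertible. By Proposition \ref{prop:atlas}(2), $p_*\cB$ is a vector bundle whose formation commutes with base change. Lemma \ref{lem:hartogs} then gives
$$H^0(X^\circ,L\otimes\cB)=H^0(\overline X,L\otimes\cB)=\Hom(f^*(p_*\cB)^\vee,L).$$
So the $t$ sections define a homomorphism $f^*\cV\to L$, where $\cV=((p_*\cB)^\vee)^{\oplus t}$ does not depend on $X$. Over $N^\circ$, composing it with the natural map $(\cB^{-1})^{\oplus t}\to p^*\cV$ gives back the $t$ sections, which embed $X^\circ$ in $\bP^{t-1}\times N^\circ$. Hence $f^*\cV\to L$ is surjective and defines a closed embedding $X\subset\bP(\cV)$.

\emph{A bounded family of substacks.} Let $Y$ be the coarse space of $\bP(\cV)_\cN$. Fix $a>0$ such that $\cO(1)\otimes\cB\otimes\cA^a$ is an ample $\bQ$-line bundle on $Y$. It restricts to $mD+ag^*A$ on $Z\subset Y$. As $D-g^*A$ is nef, the degree of $Z$ is at most $(m+a)^dv$. Let $\Delta^{(i)}$ be the reduced union of the components of $\Delta$ with coefficient $i/I$. In the same way, the corresponding subsets of $Y$ have bounded degree.

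By the theory of Chow varieties, all these closed subsets of $Y$ lie in finitely many algebraic families. Reduced closed substacks of $\bP(\cV)_\cN$ correspond to closed subsets of $Y$. So, after stratifying the parameter spaces, the substacks $X_\cN$ and $\Delta^{(i)}_\cN$ are fibers of flat families over a scheme of finite type. By Proposition \ref{prop:hilb}, these families descend to $\bP(\cV)$ over a closed subscheme $S$, which contains all the points coming from $\Sigma$. We obtain flat families $X_S$ and $\Delta^{(i)}_S$ in $\bP(\cV)\times S$ which have every member of $\Sigma$ as a fiber.

\emph{Adding the twist.} Call a point of $S$ \emph{good} if its fiber belongs to $\Sigma$. By Noetherian induction we may assume that $S$ is integral and that the good points are dense, and we may shrink $S$. So we can suppose that $S$ is smooth, that the fibers of $X_S$ are demi-normal, and that $\Delta_S=\sum\frac iI\Delta_S^{(i)}$ restricts on each fiber to a divisor with no component in the singular locus. By generic flatness we can also suppose that the finitely many sheaves
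$$\cF_j=\cO_{X_S}\big(jI(K_{X_S/S}+\Delta_S)\big),\qquad 0\le j\le m/I,$$
are flat over $S$ with $S_2$ fibers, so that they commute with base change.

The sheaf $\cF_{m/I}$ is invertible and relatively ample along the good fibers. Since $X_S$ and $\cM\times S$ are closed over $S$, we can shrink $S$ so that this holds everywhere. Then every $\cF_j$ with $j\in\bZ$ is flat and commutes with base change. By \cite[\S5]{AH}, formula \eqref{eq:AH} defines a polarized map over $S$, which comes with a homomorphism $\phi$. The conditions of Definition \ref{def:tsm} are open and hold at the good points. So an open subset of $S$ containing the good points maps to $\cK_{n,v}(\cM)$, as required.
\end{proof}

\subsection{The valuative criteria}

\begin{theorem}\label{thm:proper}
The stack $\cK_{n,v}(\cM)$ is a proper DM stack.
\end{theorem}

\begin{proof}
The stack is of finite type, so the valuative criteria can be checked on smooth curves. By Lemma \ref{lem:untwist} we may work with the pairs $(X,\Delta)$.

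\emph{Separatedness.} Take two families over $C$ and an isomorphism between them over $C^*$. Apply Lemma \ref{lem:unique} with $S=W$ to their pullbacks to $W$. The resulting extension is $G$-equivariant, because it is so on a dense open subset. Thus the diagonal is proper. It is also quasi-affine, hence finite. In characteristic $0$ this implies that the stack is DM.

\emph{Existence of limits.} Take a family $(X^*,\Delta^*)$ over $C^*$. By Lemma \ref{lem:Z}, the associated family $Z^*\to N\times C^*$ satisfies the hypotheses of Lemma \ref{lem:exist}. After a base change it extends to $(Z,\Delta_Z)\to N\times C$. Let $(Y,\Delta_Y)$ be the restriction of this extension to $N^\circ\times C$. Over $C^*$, it is the pullback of $(X^*,\Delta^*)$ to $N^\circ$.

Let $R=N^\circ\times_\cM N^\circ$. This is a scheme of finite type, and both projections $R\to N^\circ$ are smooth. So the two pullbacks of $(Y,\Delta_Y)$ to $R\times C$ are locally stable over $C$, and their log canonical classes are ample over $R\times C$. Over $C^*$ they are canonically isomorphic. By Lemma \ref{lem:unique} with $S=R$, this isomorphism extends over $C$. The extension satisfies the cocycle condition, since it does so on a dense open subset.

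As $N^\circ\to\cM$ is smooth and surjective, $(Y,\Delta_Y)$ descends to a representable morphism $(X,\Delta)\to\cM\times C$ extending the given one. The conditions in Lemma \ref{lem:untwist} can be checked after pulling back to $N^\circ$, where they hold.
\end{proof}

\subsection{Projectivity}

\begin{theorem}\label{thm:projective}
The coarse moduli space of $\cK=\cK_{n,v}(\cM)$ is projective.
\end{theorem}

\begin{proof}
Choose $m$ such that $mD$ is a line bundle on the universal family $Z\to\cK$. A power of $\lambda(mD)$ descends to the coarse space of $\cK$. There is a finite surjection $B\to\cK$ from a normal scheme \cite[Proposition 2.6]{Vis}. It suffices to show that $\lambda(mD)$ is ample on $B$.

We do this by turning the map to $N$ into a boundary divisor. Use $A$ to embed $N$ in $\bP^s$ with $s\geq2$. Let $P$ be the dual projective space, and fix a smooth hypersurface $\Gamma\subset P$ of degree $2s+3$. On $Y=Z\times P^{2c}$, let $\Gamma_i$ be the pullback of $\Gamma$ from the $i$-th copy of $P$. Let $J_i$ be the divisor on which the $i$-th hyperplane contains $g(z)$. Put
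$$\Delta_Y=\Delta_Z\times P^{2c}+\frac12\sum_{i=1}^{2c}(J_i+\Gamma_i).$$
Each of $\sum J_i$ and $\sum\Gamma_i$ has relative simple normal crossings over $Z$. So on each fiber over $B$, the boundary $\Delta_Y$ is the average of two slc boundaries, and it is slc. Moreover,
$$K_{Y/B}+\Delta_Y\sim_\bQ D\boxtimes\cO(1,\dots,1).$$
Thus $(Y,\Delta_Y)\to B$ is a family of stable pairs. By the K\"unneth formula, $\lambda(m(K_{Y/B}+\Delta_Y))$ is a positive multiple of $\lambda(mD)$, up to torsion. By Theorem \ref{thm:input}(4), it remains to show that a fiber $(Y,\Delta_Y)$ determines $(Z,\Delta_Z)\to N$ up to finitely many choices. Indeed, Lemma \ref{lem:Z}(2) then shows that it determines a point of $B$ up to finitely many choices.

There are finitely many ways to single out the divisors $J_i$ and $\Gamma_i$ in $\Delta_Y$. Fix one. The semiample divisor $\Gamma_i$ determines the $i$-th projection to $P$ on each connected component of $Y$, up to the finite group $\operatorname{Aut}(P,\Gamma)$. The semiample class $K_Y+\Delta_Y-\frac1{2s+3}\sum\Gamma_i$ determines the projection to $Z$. Finally, $J_1$ determines $g$, and the rest of the boundary determines $\Delta_Z$.
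\end{proof}

Since $\cK_n(\cM)$ is the disjoint union of the stacks $\cK_{n,v}(\cM)$, this proves Theorem \ref{intro2}.

\subsection{Deligne--Mumford targets}
Suppose that $\cM$ is DM, and let $H$ be very ample on $M$. Then the source of a twisted stable map is a proper DM stack. We call it an \emph{orbifold} if its generic stabilizers are trivial.

\begin{theorem}\label{thm:DM}
The twisted stable maps from orbifolds with $(K_X+\Delta+(2n+1)f^*H)^n=w$ form an open and closed substack of $\cK_n(\cM)$. It is proper and DM, and its coarse space is projective.
\end{theorem}

\begin{proof}
Being an orbifold is an open condition, by semicontinuity of fiber dimension. To see that it is closed, take a family $X\to C$ whose general fiber is an orbifold, and a general point of a component of $X_0$. The family is smooth there, and the stabilizer acts faithfully on the tangent space of $X$. It acts trivially on the tangent space of $X_0$ and on the normal direction, so it is trivial. The number $w$ is locally constant. It therefore suffices to show that our substack meets only finitely many $\cK_{n,v}(\cM)$.

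Let $X'$ be the coarse space of $X$. It is demi-normal, since the quotient of a node by a finite group is a node or a smooth point. There is a boundary $\Delta'$ such that $K_{X'}+\Delta'$ pulls back to $K_X+\Delta$, and $(X',\Delta')$ is slc \cite[2.41--2.43]{Kol13}. The stabilizers of $X$ embed in those of $\cM$, so the coefficients of $\Delta'$ have bounded denominators. Moreover $K_{X'}+\Delta'$ is ample over $M$.

Put $D'=K_{X'}+\Delta'+(2n+1)H$. By Lemma \ref{lem:ample} and Theorem \ref{thm:input}(1), the divisor $mD'$ is very ample for some uniform $m$. Intersecting $i$ general members of $|mD'|$ and pushing forward gives an effective cycle $\gamma_i$ on $M$ of degree at most $m^iw$. We regard it as a rational cycle on $\cM$.

By Proposition \ref{prop:atlas}(4), the morphism $p\colon\cN\to\cM$ is smooth and projective. Put $\Theta=c_1(\omega_p\otimes\cA^c)-(2n+1)H$, so that $D=D'+\Theta$. The projection formula gives
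$$v=\sum_{i=0}^n\binom di m^{-i}\deg\big(\Theta^{d-i}\cap p^*\gamma_i\big).$$
By generic flatness, each of these degrees is a constructible function on the Chow varieties of $M$. Since the $\gamma_i$ have bounded degree, $v$ takes finitely many values.
\end{proof}

\section{Birational classes of fibrations}\label{sec:bir}

In this section $I=1$. Let $M^s\subset M$ be the open set over which all stabilizers of $\cM$ are finite, and put $\cM^s=q^{-1}(M^s)$. This is a separated DM stack with coarse space $M^s$.

A map $\xi\colon Y\to\cM^s$ from a variety is \emph{of general type} if, for a general point $\Spec k\to\cM$ of its image, the components of $Y\times_\cM\Spec k$ are of general type. Points count as varieties of general type, so this holds whenever $Y\to M$ is generically finite. Two maps are \emph{birational} if they become isomorphic on dense open subsets of their sources.

Let $\cK_n^{\mathrm{can}}(\cM)\subset\cK_n(\cM)$ be the locus where $\Delta=0$, the stack $X$ is connected with canonical singularities, and some point of $X$ has trivial stabilizer and maps to $\cM^s$.

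\begin{theorem}\label{thm:bir}
The substack $\cK_n^{\mathrm{can}}(\cM)$ is open. Its $k$-points correspond bijectively to the birational classes of maps of general type from $n$-dimensional varieties to $\cM^s$.
\end{theorem}

\begin{proof}
The conditions that $\Delta=0$ and that $X$ is connected and canonical can be tested on the proper DM stack $X_\cN$. They are open, the last by \cite{Kaw}. The inertia of $X$ is finite over $\cM^s$, so the points of $f^{-1}(\cM^s)$ with trivial stabilizer form an open substack. By flatness, its image in the base is open.

A point of $\cK_n^{\mathrm{can}}(\cM)$ gives a map to $\cM^s$ from a dense open subscheme of $X$. This map is of general type, since the general fibers of $f$ have canonical singularities and ample canonical class. For proper morphisms with canonical singularities, the algebra $\bigoplus_j f_*\cO_X(jK_X)$ is a birational invariant over $\cM$, as one checks after pulling back to $W$. So the birational class determines $X\to\cM$.

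Conversely, let $\xi\colon Y\to\cM^s$ be of general type. We may assume that $Y$ is smooth and is open in a projective variety $Y_1$ mapping to $M$. The section $Y\to Y\times_M\cM$ is finite, because $\cM^s$ has finite diagonal. Let $Y_2$ be the normalization of $Y_1\times_M\cM$ in $Y$. It is representable and projective over $\cM$, and it contains $Y$ as a dense open substack.

Let $h\colon Y_3\to\cM$ be a functorial resolution of $Y_2$. The canonical class of $Y_3\times_\cM W$ is big over $W$, by hypothesis. By \cite[Theorem 1.2]{BCHM}, the algebra $\bigoplus_j h_*\omega_{Y_3}^j$ is finitely generated. Its $\Proj$ over $\cM$ is birational to $Y$, has canonical singularities, and has relatively ample canonical class. By Lemma \ref{lem:untwist} it defines the required point.
\end{proof}

Two fibrations are \emph{square birational} if a birational map of their bases lifts to an isomorphism of their generic fibers. A fibration has \emph{maximal variation} if the rational map from its base to the moduli space of the fibers is generically finite.

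\begin{Cor}\label{cor:fano}
Consider fibrations of maximal variation over $n$-dimensional varieties, whose general fiber is a K-stable Fano variety of fixed dimension and volume. Their square birational classes are the points of an open substack of a disjoint union of proper DM stacks with projective coarse spaces. Every point of this union is a family of K-semistable Fano varieties over an slc stack. The same holds with stable varieties in place of both K-stable and K-semistable Fano varieties.
\end{Cor}

\begin{proof}
The K-moduli stack $\cM$ is projective, and its K-stable points form $\cM^s$ \cite{Xu}. A fibration as in the statement restricts to a family over a dense open subset of its base. Square birational classes are then the birational classes of generically finite maps to $\cM^s$. These form an open substack of $\cK_n^{\mathrm{can}}(\cM)$, namely the locus where $f$ is quasi-finite at some point. Now apply Theorems \ref{intro2} and \ref{thm:bir}. For the last statement, take $\cM$ to be the moduli stack of stable varieties \cite{Kol23}.
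\end{proof}

\begin{Remark}
If $\cM^s$ is dense in $\cM$, one can also keep all sources DM. Kirwan's partial desingularization, in the form of \cite{ER}, gives a morphism $\cM'\to\cM$ from a projective DM stack which is an isomorphism over $\cM^s$. Theorems \ref{thm:DM} and \ref{thm:bir} for $\cM'$ then give a second compactification of the same set of birational classes.
\end{Remark}

\section{Two examples of limits}\label{sec:ex}

We close by showing that the sources cannot be restricted to the kinds of stacks used in \cite{AV} and \cite{BI}.

\begin{EG}
For $i=1,2$, take a one-parameter family of \'etale $G_i$-covers of curves of genus at least $2$. Suppose that its limit is a twisted curve $\cC_i\to BG_i$ which has a node with stabilizer $\mu_e$, where $e>1$. The product of the two families is a family of twisted stable maps from surfaces to $B(G_1\times G_2)$. By Theorem \ref{thm:proper}, $\cC_1\times\cC_2$ is its only limit. At a pair of such nodes the stabilizer is $\mu_e\times\mu_e$, and it acts trivially on the canonical bundle. So the source is not cyclotomic, and its stack structure is not determined by the singularities of its coarse space.
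\end{EG}

\begin{EG}\label{ex:artin}
Let $\bG_m$ act on $\bP^4$ with weights $(1,1,-1,-1,0)$, and let $\cM$ be the quotient of the semistable locus. Where the last coordinate is nonzero, $\cM=[(\mathbb A^2\times\mathbb A^2)/\bG_m]$ and $M$ is a threefold node. Take $n=0$, and consider the family of stable points $(x,ty)$, where $x,y\in\mathbb A^2$ are nonzero. As maps from a point to $\cM$, these have three different limits after base change: $(x,0)$, $(0,y)$ and $(0,0)$.

As twisted stable maps, they extend to the family
$$[\{\alpha\beta=t\}/\bG_m]\to\cM,\qquad(\alpha,\beta)\mapsto(\alpha x,\beta y).$$
This family is locally stable, and its fibers are finite over $\cM$. So the unique limit is the Artin stack $[(kx\cup ky)/\bG_m]$, whose three points are the three limits above. As $x$ and $y$ vary, these limits are parametrized by $\bP^1\times\bP^1$, the exceptional divisor of the blow-up of the node.
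\end{EG}

\end{document}
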